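\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lovlp}{L_{\Delta T}}
\newcommand{\eq}[1]{Eq.~(\ref{#1})}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Temperature Chaos and a Bound on the Overlap Length
in Short-Range Heisenberg Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Temperature chaos is proved for the undiluted nearest-neighbor Heisenberg spin
glass, and for all $n$-vector spin glasses in dimension $d\ge2$, with a class of
symmetric broad-tailed exchange distributions that includes the Lorentzian and
every stretched exponential. The correlation between the equilibrium states at
any two distinct temperatures decays faster than every power of the distance,
for spins and for chiralities, uniformly in the sample size. The decay has set
in by the length $|\Delta T|^{-2-o(1)}$ for either sign of the shift. The overlap
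length is therefore finite, and the chaos exponent obeys $1/\zeta\le2$. No
assumption on the nature of the low-temperature phase is made.
\end{abstract}

\maketitle

A small change of temperature can restart the aging of a spin glass. The droplet
theory \cite{BM,FH} attributes this to temperature chaos: equilibrium states at
$T$ and $T+\Delta T$ are unrelated beyond an overlap length
$\Lovlp\sim|\Delta T|^{-1/\zeta}$. J\"onsson, Yoshino and Nordblad \cite{JYN}
found that heating and cooling of the Heisenberg-like alloy Ag(Mn) are described
by one such length, with $1/\zeta=2.6\pm0.5$. Berthier and Bouchaud \cite{BB}
objected that the same analysis succeeds in a simulation where they consider
chaos irrelevant. Later evidence for chaos has come from simulations
\cite{Krz,KK,Janus} and from experiments on Cu(Mn) \cite{Zhai}.
Proofs have been given for generic mean-field models \cite{Pan}, recently for the
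Sherrington--Kirkpatrick model \cite{AL}, and for the free energy of a continuum
polymer at widely separated temperatures \cite{GGH}. For the Edwards--Anderson
model, temperature chaos has been derived from the hypothesis of a reentrant
phase boundary \cite{NOO}, and chaos under a random change of the
\emph{couplings} has been proved \cite{Cha,CKS}. We know of no published
unconditional proof of temperature chaos in a short-range spin glass on
$\mathbb Z^d$.

In this Letter we give one for vector spins. The difficulty is that a temperature
shift, unlike a change of couplings, supplies no new randomness. We use an exact
identity on a plaquette with two vacant corners, in which the temperature appears
as a coefficient. Strong bonds then allow us to move a small vacancy cluster,
and with it this identity, to any bond of the lattice. As a result, the shift
damps the sign of a typical coupling much as random noise would. The last step
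uses Chatterjee's observation \cite{Cha} that a long-distance correlation must
involve a whole path of couplings.

We consider unit spins $S_x\in\mathbb R^n$, $n\ge1$, on a finite box or torus of
the lattice $\mathbb Z^d$, $d\ge2$, with energy
\begin{equation}
\mathcal H=-\sum_{\langle xy\rangle}J_{xy}\,S_x\cdot S_y .
\end{equation}
The couplings are independent with a symmetric law $\mu$. We assume that, for some
$a,p,c_0>0$,
\begin{equation}
\mu(dt)\ge c_0e^{-|t|^a}dt,\qquad \int|t|^p\mu(dt)<\infty,\qquad
a\,(1+2B/p)<1,
\label{hyp}
\end{equation}
where $D=2d\,3^d$ and $B=d(3D+4)+1$. The value of $B$ plays no role in the
following examples. The Lorentzian and all Student laws qualify, on taking $a$
small. Every density proportional to $e^{-|t|^a}$ with $a<1$ qualifies, on taking
$p$ large. So does a Gaussian or $\pm J$ law with an arbitrarily small admixture of
one of these.

Distances are measured in the maximum norm, and $B_r$ is the ball of radius $r$
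around the origin. The sample is assumed to contain $B_{r+1}$. Spins outside $B_r$
may be fixed to values independent of the couplings that touch $B_r$. An
observable $O$ is called \emph{admissible} if $|O|\le1$, it depends only on spins in
$B_{r/4}$ and outside $B_r$, and it changes sign when all spins in $B_{r/4}$ are
reversed. Examples are $S_0\cdot S_y$ with $y$ outside $B_r$, and the product of
two distant scalar chiralities $S_x\cdot(S_{x+e_1}\times S_{x-e_1})$ \cite{Kaw}.
We write $\av{\cdot}_\beta$ for the thermal average at $\beta=1/T$, and $\E$ for
the disorder average.

\medskip\noindent\textbf{Theorem.} \emph{Assume \eq{hyp}, and fix
$0<\beta_-<\beta_+$ and $0<\eta<1$. There are $c>0$ and $r_0$ such that, for all
$r\ge r_0$, all $\beta_1,\beta_2\in[\beta_-,\beta_+]$ and all admissible
$O_1,O_2$,}
\begin{equation}
\bigl|\E\,\av{O_1}_{\beta_1}\av{O_2}_{\beta_2}\bigr|
\le \exp\bigl[-(\beta_1-\beta_2)^2\,r^{1-\eta}\bigr]+r^{-c\ln\ln r}.
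\label{main}
\end{equation}
\emph{The constants do not depend on the sample size or the boundary condition.}
\medskip

To prove this, we condition on the couplings that do not touch $B_r$ and regard
$f_i=\av{O_i}_{\beta_i}$ as a function of the others. Choose $s\in(0,1]$ with
$a(1+s+2B/p)\le1$. All scales are tied to one large integer $k$:
\begin{equation}
\ell=k^{3D+2},\qquad L=k^2\ell,\qquad R=k^{B/p},\qquad K=k^{1+s}R^2 .
\label{scales}
\end{equation}
Thus $K^a\le k$ and $L^dR^{-p}=1/k$. Constants $C,c$ depend only on $d$, $n$,
$\beta_\pm$ and the data in \eq{hyp}. A quantity is \emph{moderate} if it is at
most $C^k$, and \emph{negligible} if it is at most $(Ck^{-s})^k$. The product of
a moderate and a negligible quantity is negligible. We write $\varepsilon$ for
any negligible quantity, and assume $r\ge C^k$ with $C$ large.

We first create vacancies. Let $\varphi_0,\varphi_1$ vanish outside $[-1/k,1/k]$,
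and on this interval be the polynomials of degree at most $k$ that satisfy
$\int\varphi_jP=P^{(j)}(0)$ for every polynomial $P$ of degree at most $k$. Their
Legendre expansions show that $\varphi_0$ is even, $|\varphi_0|\le Ck^3$ and
$|\varphi_1|\le Ck^6$. Giving imaginary parts to some couplings multiplies the
Boltzmann weight by a phase of angle at most $\beta_+\sum|{\rm Im}\,J_e|$. Hence
$f_i$ is analytic, with $|f_i|\le2$, as long as this bound is below $\pi/3$. By
Taylor's theorem, integration against these kernels in a bounded number of
couplings reproduces the values and mixed first derivatives of $f_i$, or of
$f_1f_2$, with negligible error. This holds uniformly in all the couplings.

Now replace $\mu$ by
\begin{equation}
\nu=\mu+\rho\,[\delta_0-\varphi_0(t)\,dt],\qquad \rho=ck^{-3}.
\end{equation}
For small $c$ this is a symmetric probability law. It equals $\mu$ outside
$[-1,1]$, dominates $\frac12c_0e^{-|t|^a}dt$, and gives mass at least $\rho$ to
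$J=0$. Changing one bond at a time shows that $\E f_1f_2$ changes by at most
$r^d\varepsilon$. From now on the couplings have law $\nu$, and $(\cdot,\cdot)$
and $\|\cdot\|$ refer to $L^2$ of the disorder. A site is \emph{empty} if all its
couplings vanish.

A \emph{cell} $\Lambda$ is a cube of $\ell^d$ sites in $B_r\setminus B_{r/4}$. Its
\emph{core} consists of the sites $x$ with $x+[-3,3]^d\subset\Lambda$. Put
$\delta=\beta_1^2-\beta_2^2$. An operator $X$ acting only on the couplings inside
$\Lambda$ is called \emph{null} if
\begin{equation}
\delta\,X=A_1-A_2,\qquad \|A_i\|\ \text{moderate},\qquad
\|A_if_i\|\ \text{negligible},
\label{null}
\end{equation}
where the $A_i$ also act only inside $\Lambda$. Informally, $X$ annihilates
whatever the two temperatures have in common. A sum of moderately many null
operators with moderate coefficients is null. Multiplication on the left by a
contraction acting inside $\Lambda$ preserves nullity. Finally, $X$ is null if
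$\|X\|$ is moderate and $\|Xf_1\|$ is negligible, since we may take $A_2=0$. Our
aim is to show that dependence on the sign of a coupling is null.

Fix a core site $x$, and let $F$ be the set of bonds inside $x+[-3,3]^d$. For
$\omega\in[-2K,2K]^F$ define the smoothed evaluation
\begin{equation}
[\omega]\psi=\int\psi(t,J_{F^c})\prod_{e\in F}\varphi_0(t_e-\omega_e)\,dt_e .
\end{equation}
The density of $\nu$ is at least $ce^{-3k}$ on the range of integration, so
$[\omega]$ has moderate norm by the Cauchy--Schwarz inequality. Also
$[\omega]f_i=f_i(\omega,J_{F^c})+O(\varepsilon)$. We write $\omega\sim\omega'$ if
$[\omega]-[\omega']$ is null. In Lemma 1 all named sites lie in $x+[-2,2]^d$, so
that all their bonds belong to $F$.

\medskip\noindent\textbf{Lemma 1.} \emph{We have $\omega\sim\omega'$, with uniform
constants, in each of the following cases.}

(i) Dangling move. \emph{They differ on one bond, and all other couplings at one
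of its ends vanish.}

(ii) Plaquette move. \emph{They differ on one bond, which lies on a plaquette
whose other two corners are empty.}

(iii) Transfer move. \emph{There is a plaquette $z,u,w,u'$, in cyclic order, with
$z$ empty. The bond $zu$ lies on a second plaquette whose other two corners are
empty. All entries of $\omega$ and $\omega'$ are at most $2R$ in modulus, and the
only changes are $\omega'_{uw}=0$ and
$\omega'_{u'w}=\omega_{u'w}+\omega_{uw}$.}

\medskip\noindent\emph{Proof.}
(i) The integral $\int e^{\beta JS\cdot S'}dS$ does not depend on $S'$. Hence $f_1$
does not depend on this coupling.

(ii) Let the bond be $e=uw$, and let $J_1,J_2,J_3$ be the other couplings of the
plaquette. Integrating out the two empty corners multiplies the Boltzmann weight
by a factor that is independent of the spins if any $J_j$ vanishes. Since
$\int S^\alpha S^{\alpha'}dS=\delta_{\alpha\alpha'}/n$, the coefficient of
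$J_1J_2J_3$ in this factor is $\beta^3S_u\cdot S_w/n^2$. For any value of $J_e$
we therefore have
\begin{equation}
\partial_1\partial_2\partial_3f_i\big|_{J_1=J_2=J_3=0}
=\frac{\beta_i^3}{n^2}\,{\rm Cov}_{\beta_i}(O_i,S_u\cdot S_w)
=\frac{\beta_i^2}{n^2}\,\partial_ef_i .
\label{plaq}
\end{equation}
Let $I$ be obtained from $[\omega]$ by replacing $\varphi_0$ with $\varphi_1$ on
these three bonds and integrating the $e$ entry from $\omega_e$ to $\omega'_e$.
Its norm is moderate. By \eq{plaq}, the operators
$A_i=\beta_i^2([\omega']-[\omega])-n^2I$ satisfy \eq{null} for
$X=[\omega']-[\omega]$.

(iii) For $K\le t\le2K$, let $\omega_t$ be $\omega$ with the couplings $zu'$ and $zu$
set equal to $t$. A dangling move on $zu'$ followed by a plaquette move on $zu$
gives $\omega\sim\omega_t$. Likewise $\omega'\sim\omega'_t$. At $t=\infty$ the spins
at $u,z,u'$ are locked together and the transfer has no effect. We reach this
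limit by extrapolation.

Put $\kappa=\beta_1t$. Let $h,h'$ be $\beta_1$ times the fields exerted on $u,u'$ by
their neighbors other than $z$. Then $|h|,|h'|\le H$, where $1\le H\le CR$.
Integrating out $S_u$ and $S_{u'}$ gives
\begin{equation}
f_1(\omega_t)=\frac{\av{O_1G(h)G(h')}_*}{\av{G(h)G(h')}_*},\qquad
G(h)\propto\int e^{(\kappa S_z+h)\cdot(S-S_z)}\,dS .
\label{ratio}
\end{equation}
Here $\av{\cdot}_*$ is the thermal average with $u,u'$ removed and the field $h+h'$
acting on $S_z$. It is the same for $\omega$ and $\omega'$.

For $n\ge2$ put $\alpha=(n-1)/2$ and $\xi=1-S\cdot S_z$. We normalize $G$ as
\[
G(h)=\frac{\kappa^\alpha}{\Gamma(\alpha)}\int_0^2e^{-\kappa\xi}\xi^{\alpha-1}g(\xi)\,d\xi,
\qquad
g(\xi)=\Bigl(1-\frac\xi2\Bigr)^{\alpha-1}e^{-\xi h\cdot S_z}
\int\cosh\bigl(\sqrt{\xi(2-\xi)}\,h\cdot\tau\bigr)d\tau ,
\]
where $\tau$ is uniform on the unit vectors orthogonal to $S_z$. The function $g$ is
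analytic and bounded by $C$ for $|\xi|\le H^{-2}$. Its Taylor coefficients thus
satisfy $g_0=1$ and $|g_j|\le CH^{2j}$. For real $\xi$ the factor
$g(\xi)(1-\xi/2)^{1-\alpha}$ is at most $e^{H\sqrt{2\xi}}\le e^{1+\kappa\xi/2}$,
because $\kappa\ge H^2$. We may therefore set $g=0$ for $\xi>1$, at a cost
$O(\kappa^\alpha e^{-\kappa/2})$. Treating $2H^2\xi\le1$ and $2H^2\xi>1$
separately, we then find for all $\xi>0$ that
\[
\Bigl|g(\xi)-\sum_{j<k}g_j\xi^j\Bigr|\le(CH^2\xi)^k\,e^{\kappa\xi/2}.
\]
Integration gives
\begin{equation}
G(h)=\sum_{j<k}g_j\,\frac{\Gamma(\alpha+j)}{\Gamma(\alpha)}\,\kappa^{-j}
+O\bigl((CkH^2/\kappa)^k\bigr).
\label{watson}
\end{equation}
The error is negligible by the choice of $K$. The sum differs from $1$ by at most
$1/20$ in the complex disk $|1/\kappa|\le c/(kH^2)$. For $n=1$ we have
$G(h)=1+e^{-2\kappa-2h\cdot S_z}$, and the same statements hold with the sum
replaced by $1$.

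Inserting \eq{watson} in \eq{ratio} yields
$f_1(\omega_t)=\Phi(1/t)+O(\varepsilon)$. Here $\Phi$ is analytic and bounded by $2$
in a disk of radius $c/(kR^2)$, and $\Phi(0)=\av{O_1}_*$. Choose the nodes
$1/t_j=(k+j)/(2kK)$, $j=1,\dots,k$. The Lagrange weights for extrapolation to zero
are $c_j=\prod_{m\ne j}(k+m)/(m-j)$. They satisfy $\sum_jc_j=1$ and
$\sum_j|c_j|\le(4e)^k$. The nodes lie within a fraction $Ck^{-s}$ of the radius of
the disk, so the Taylor remainder of $\Phi$ after $k$ terms is negligible there.
Hence
\[
\sum_jc_jf_1(\omega_{t_j})=\av{O_1}_*+O(\varepsilon)
=\sum_jc_jf_1(\omega'_{t_j})+O(\varepsilon).
\]
Thus $\sum_jc_j([\omega_{t_j}]-[\omega'_{t_j}])$ is null. Together with
$\omega\sim\omega_{t_j}$, $\omega'\sim\omega'_{t_j}$ and $\sum_jc_j=1$, this proves
(iii). $\square$
\medskip

These moves allow a vacancy cluster to grow. Write $\omega^U$ for $\omega$ with all
sites of $U$ emptied, and call $Q_x=x+\{-1,0,1\}^d$ the \emph{block} at $x$.

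\medskip\noindent\textbf{Lemma 2.} \emph{If $\omega\in[-R,R]^F$ and $x'$ is a
neighbor of $x$, then $\omega^{Q_x}\sim\omega^{Q_x\cup Q_{x'}}$.}

\medskip\noindent\emph{Proof.}
Say $x'=x+e_1$. We empty the new face $Q_{x'}\setminus Q_x$ one site at a time. We
begin at its center, and choose each later site adjacent to an earlier one. Let
$U$ be the set emptied so far, let $u$ be the next site, and put
$z=u-e_1\in Q_x$. We start from $\omega^U$ and treat each lattice direction
$v\perp e_1$ in turn.

If $z+v\in Q_x$, then $z$ and $z+v$ are empty. A plaquette move sets the coupling
between $u$ and $u+v$ to zero. This covers all directions when $u$ is the center
of the face.

Otherwise $u'=z+v$ and $w=u+v$ lie outside $Q_x\cup Q_{x'}$. Since $u$ is not the
center, it has an earlier neighbor $u+v_0$ in the face. Both $u+v_0$ and $z+v_0$
are empty, so a transfer move shifts the coupling $uw$ onto $u'w$. Each bond $u'w$
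receives at most one transfer, and its coupling stays below $2R$ in modulus.

Only the bond from $u$ to $u+e_1$ now remains at $u$, and a dangling move removes
it. As $z$ and $u$ are then both empty, plaquette moves restore each coupling
$u'w$ to its original value. We have reached $\omega^{U\cup\{u\}}$ in a bounded
number of moves. $\square$
\medskip

Next we let the block travel, as a mobile vacancy does in kinetically constrained
models \cite{FA}. Let $\mathcal G_\Lambda$ be the event that no coupling inside
$\Lambda$ exceeds $R$ in modulus and that some block centered in the core is empty.
This event depends only on the magnitudes $|J|$. Let $P_e$ be the orthogonal
projection onto functions that are odd in $J_e$. A \emph{core bond} is a bond with
an end in the core.

\medskip\noindent\textbf{Lemma 3.} \emph{For every core bond $e$, the projection
$X_e=1_{\mathcal G_\Lambda}P_e$ is null.}

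\medskip\noindent\emph{Proof.}
Define $(Z_U\psi)(J)=\psi(J^U)$. Since $\nu(\{0\})\ge\rho$, the norm of $Z_U$ is
moderate when $U$ consists of one or two blocks. Let $x,x'$ be neighboring core
sites, and let $U$ be $Q_x$ or $Q_x\cup Q_{x'}$. On $\mathcal G_\Lambda$, the operator
$Z_U$ differs from $\psi\mapsto[J_F^U]\psi$ by an operator that has moderate norm
and is negligible on $f_1$.

The operators $A_i$ constructed in Lemmas 1 and 2 depend continuously on $\omega$,
obey uniform bounds, and produce functions independent of $J_F$. We may therefore
substitute $\omega=J_F$ in Lemma 2 without increasing these bounds. It follows
that $1_{\mathcal G_\Lambda}(Z_{Q_x}-Z_{Q_x\cup Q_{x'}})$ is null. Exchange $x$ and
$x'$, subtract, and sum along a path of at most $d\ell$ steps. This shows that
$1_{\mathcal G_\Lambda}(Z_{Q_x}-Z_{Q_y})$ is null for any two core sites $x,y$.

Let $y$ be an end of $e$ in the core. Partition $\mathcal G_\Lambda$ into events
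$\mathcal G_x$, according to the center $x$ of the first empty block in some fixed
order. On $\mathcal G_x$ we have $\psi=Z_{Q_x}\psi$. Also $P_eZ_{Q_y}=0$, and $P_e$
commutes with $1_{\mathcal G_\Lambda}$. Therefore
\[
X_e=P_e1_{\mathcal G_\Lambda}(1-Z_{Q_y})
=\sum_xP_e1_{\mathcal G_x}(Z_{Q_x}-Z_{Q_y}),
\]
which is null. $\square$
\medskip

We now turn nullity into damping, by an argument in the spirit of the
detectability lemma \cite{AALV}. Let $N_\Lambda=\sum_eX_e$, summed over the core
bonds of $\Lambda$.

\medskip\noindent\textbf{Lemma 4.} \emph{For any family of disjoint cells,}
\begin{equation}
|(f_1,f_2)|\le r^d\varepsilon+
\bigl(f_2,\,e^{-\gamma\sum_\Lambda N_\Lambda}f_2\bigr)^{1/2},
\qquad \gamma=\delta^2C^{-k}.
\label{damp}
\end{equation}

\noindent\emph{Proof.}
In one cell, stack the $X_e$ into a column operator $X$, so that $X^*X=N_\Lambda$.
Stack the operators of \eq{null} in the same way. Then $\delta X=A_1-A_2$, with
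$\|A_if_i\|\le\varepsilon$ and $\|A_i\|\le M$ for some moderate $M\ge1$. Put
$W_i=1-M^{-2}A_i^*A_i$. We have $0\le W_i\le1$ and
$\|W_if_i-f_i\|\le\varepsilon$.

For any $\psi$, set $\psi'=W_2\psi$. Since $W_i^2\le W_i$,
\[
\|W_1W_2\psi\|^2\le\|\psi\|^2-M^{-2}\bigl(\|A_2\psi\|^2+\|A_1\psi'\|^2\bigr).
\]
Moreover $\|A_1\psi\|\le\|A_1\psi'\|+\|A_2\psi\|$, whence
\[
\delta^2\|X\psi\|^2\le\bigl(\|A_1\psi'\|+2\|A_2\psi\|\bigr)^2
\le5\bigl(\|A_1\psi'\|^2+\|A_2\psi\|^2\bigr).
\]
With $V_\Lambda=W_1W_2$ and $\gamma=\delta^2/(5M^2)$, this gives
$V_\Lambda^*V_\Lambda\le1-\gamma N_\Lambda\le e^{-\gamma N_\Lambda}$.

Different cells act on different tensor factors. Applying the contraction $W_i$ of
every cell to $f_i$ changes it by at most $r^d\varepsilon$ in norm. Hence
$(f_1,f_2)=(f_1,\prod_\Lambda V_\Lambda f_2)+O(r^d\varepsilon)$. Inequalities between
positive operators are preserved by tensor products, so the Cauchy--Schwarz
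inequality gives \eq{damp}. $\square$
\medskip

\noindent\emph{Proof of the Theorem.}
At fixed magnitudes, the signs of the nonzero couplings are independent and
unbiased. We expand
\[
f_2=\sum_Y\hat f(Y;|J|)\prod_{e\in Y}{\rm sgn}\,J_e,\qquad
\sum_Y\hat f(Y;|J|)^2\le1,
\]
where $Y$ runs over sets of bonds with nonzero couplings. On the term $Y$, the
operator $N_\Lambda$ multiplies by the number of core bonds of $\Lambda$ in $Y$ if
$\mathcal G_\Lambda$ holds, and by zero otherwise.

As in Ref.~\cite{Cha}, every contributing $Y$ contains a path from $B_{r/4}$ to the
outside of $B_r$. Indeed, suppose it does not. Let $U\subset B_r$ consist of
$B_{r/4}$ and the sites joined to it by $Y$. Reversing the couplings on the boundary
of $U$ is a gauge transformation that changes the sign of $f_2$. It leaves the
monomial of $Y$ unchanged, so $\hat f(Y;|J|)=0$.

Call a bond \emph{strong} if $|J_e|>R$. Consider the following two conditions on
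the magnitudes:

(a) every cell has an empty block centered in its core;

(b) every ball of radius $2L$ centered in $B_r$ meets fewer than $k$ strong bonds
that touch $B_r$.

\noindent A core accommodates at least $c\ell^d$ blocks with disjoint sets of bonds,
each empty with probability at least $\rho^D$. A given cell thus violates (a) with
probability at most $e^{-c\ell^d\rho^D}\le e^{-ck^2}$. The mean number of strong
bonds meeting a ball in (b) is at most $CL^dR^{-p}=C/k$. A given ball thus
violates (b) with probability at most $(C/k)^k$. So (a) and (b) hold except with
probability $r^d\varepsilon$.

Divide $B_r\setminus B_{r/4}$ into $k$ concentric shells of equal width. For each
shell, tile $\mathbb Z^d$ by cubes of side $\ell$, with an independent and uniformly
random shift. Keep as cells the cubes contained in that shell. \eq{damp} holds for
every choice of the shifts, so we may average it over them.

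Fix magnitudes satisfying (a) and (b), and a contributing set $Y$ with a
self-avoiding path as above. Call a bond \emph{clean} if both its ends are farther
than $\ell$ from all the strong bonds considered in (b). The path crosses the middle
third of each shell. Cut this crossing into at least $r/(8kL)$ consecutive pieces,
each stopped when it first reaches distance $L$ from its starting point. A piece
contains a step from distance $j$ to distance $j+1$ for each $j<L$. By (b), fewer
than $k(2\ell+4)<L$ values of $j$ are affected by strong bonds. Each piece therefore
contains a clean bond. Select one bond per piece, without reference to the shifts.

A selected bond is a core bond of a kept cell with probability at least
$1-6d/\ell$. In that case $\mathcal G_\Lambda$ holds for this cell, by cleanness and
(a). By Markov's inequality, at least half of the selected bonds of a shell are core
bonds, except with probability $12d/\ell$. The shifts are independent, so all $k$
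shells fail with probability at most $(12d/\ell)^k$, which is negligible. If some
shell does not fail, then $\sum_\Lambda N_\Lambda\ge r/(16kL)$ on the term $Y$. The
average over shifts of the inner product in \eq{damp} is thus at most
$r^d\varepsilon+e^{-\gamma r/(16kL)}$.

We return to the law $\mu$ and use $|\delta|\ge2\beta_-|\beta_1-\beta_2|$. For a
constant $C_1>1$, all large $k$ and all $r\ge C_1^k$, we obtain
\[
|\E f_1f_2|\le r^d(C_1k^{-s})^{k/2}+\exp\bigl[-(\beta_1-\beta_2)^2\,r/C_1^k\bigr].
\]
The choice $k=\lfloor\eta\ln r/\ln C_1\rfloor$ gives \eq{main}. $\square$
\medskip

We now draw the consequences. On a torus with $\mathcal N$ sites, consider
\[
C_{T_1,T_2}(x)=\E\,\av{S_0\cdot S_x}_{\beta_1}\av{S_0\cdot S_x}_{\beta_2}.
\]
The Theorem applies with $r=|x|-3$. Define $\Lovlp$ as the distance beyond which
$|C_{T_1,T_2}|$ stays below a fixed positive threshold in all such samples. Then,
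for every $\eta>0$ and either sign of $\Delta T$,
\begin{equation}
\Lovlp\le C_\eta\,|\Delta T|^{-2-\eta}.
\label{length}
\end{equation}
Summing \eq{main} over $x$ controls the overlap
$q^{\alpha\alpha'}=\mathcal N^{-1}\sum_xS_x^\alpha\tilde S_x^{\alpha'}$ of two replicas
$S,\tilde S$ at the two temperatures:
\begin{equation}
\E\Bigl\langle\sum_{\alpha,\alpha'}(q^{\alpha\alpha'})^2\Bigr\rangle
=\frac1{\mathcal N}\sum_xC_{T_1,T_2}(x)
\le\frac{C_\eta\,|\Delta T|^{-2d-\eta}}{\mathcal N}.
\end{equation}
At fixed $\Delta T\ne0$ the overlap is thus at most of order $\mathcal N^{-1/2}$, as
for independent samples. The same bounds hold for chiralities, so chiral-glass
order, if present, is chaotic too.

If an ordered phase obeys $\Lovlp\sim|\Delta T|^{-1/\zeta}$, then \eq{length} forces
$1/\zeta\le2$. In terms of the droplet relation $\zeta=d_s/2-\theta$, this reads
$\theta\le(d_s-1)/2$. Values of $\zeta$ close to $1$, as reported for Ising
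simulations \cite{KK} and for Cu(Mn) \cite{Zhai}, are allowed. The value
$1/\zeta=2.6$ of Ref.~\cite{JYN} cannot be the asymptotic equilibrium exponent of
any Heisenberg model satisfying \eq{hyp}. This does not contradict the
measurements, which concern dynamical lengths in an alloy with long-range
exchange.

The result has definite limits. It concerns equilibrium, and it does not derive
the dynamical scaling function of Ref.~\cite{JYN}. It holds whether or not the
model orders at positive temperature, and it does not decide that question. It
does not cover purely Gaussian or $\pm J$ couplings. The tail condition enters
because \eq{watson} needs bonds of strength $K\gg k$, at a probability cost no
worse than $e^{-Ck}$.

In summary, the equilibrium states of a short-range Heisenberg spin glass with
broad-tailed exchange decorrelate under every temperature shift, with a single
bound on the overlap length for heating and cooling. The finite overlap length
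inferred from the experiments of Ref.~\cite{JYN} is thereby a theorem for this
class of models. Extending it to light-tailed exchange and to aging dynamics
remains open.

\end{document}
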